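\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\clip}{\operatorname{clip}}

\begin{document}

\title{The quantum query exponent of large cliques\\ by dimension-free interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum walk algorithm, known for two decades, decides whether an $n$-vertex graph contains a clique on $r\ge4$ vertices with $\widetilde O(n^{2-2/r})$ queries to the adjacency matrix. We prove that its exponent is optimal to first order in $1/r$: for every $\eps>0$ and every sufficiently large fixed $r$, the problem requires $\Omega(n^{2-(2+\eps)/r})$ quantum queries. We also show that every fixed pattern of average degree $d$ requires $n^{2-O(1/d)}$ queries, which gives the exponent $2-\Theta(1/r)$ for the biclique $K_{r,r}$.

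Both bounds come from an interpolation formula resembling one of Becker, Klein, Slote, Volberg and Zhang. It approximates the state of an algorithm on a graph containing the pattern by a signed combination of its states on graphs without the pattern, with coefficients independent of $n$.
\end{abstract}

\subjclass[2020]{68Q12, 68Q17, 05C80, 41A63}
\keywords{Quantum query complexity, clique detection, interpolation formula}

\maketitle

\section{Introduction and motivation}

Subgraph detection is the task of deciding whether an $n$-vertex graph contains a copy of a fixed graph $H$. We write $Q_H(n)$ for the number of queries to the adjacency matrix that a quantum algorithm needs to do so with error at most $1/3$. This paper concerns the growth of $Q_H(n)$ when $H$ is a large clique. The results are stated in Section~\ref{sect:main}.

The basic algorithm adapts Ambainis's quantum walk \cite{Amb}. It stores all edges among $\delta n$ vertices and exchanges one vertex at a time. For a pattern on $r$ vertices this costs about
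\begin{equation}\label{eq:walk}
(\delta n)^2+\delta^{-r/2}(\delta n)^{3/2}
\end{equation}
queries, and the best choice of $\delta$ is close to $n^{-1/r}$. Refining this walk, Childs and Eisenberg \cite{CE}, for cliques, and Magniez, Santha and Szegedy \cite{MSS}, for all $H$, obtained
\begin{equation}\label{eq:upper}
Q_H(n)=\widetilde O\big(n^{2-2/r}\big)\qquad\text{if $H$ has $r\ge 4$ vertices.}
\end{equation}
Learning graphs later lowered the exponent \cite{Zhu,LMS}, for cliques by $O(r^{-3})$.

The walk uses almost nothing about the problem beyond the size of a certificate, so it is natural to ask whether the saving $2/r$ in \eqref{eq:upper} can be increased. The precedents point both ways. For $k$-sum on $N$ numbers, the corresponding bound $O(N^{k/(k+1)})$ is optimal \cite{BS}. For $k$-distinctness, where a part of a certificate can be recognized as such, it drops to $o(N^{3/4})$ \cite{Bel12}. Parts of a clique can be recognized too.

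Lower bounds have been slow to come. Because certificates have constant size, the adversary method with nonnegative weights stops at $\Omega(n)$ \cite{SS}, and no superlinear bound was known for any $H$ before the recent work of Gilani and Zhou \cite{GZ}. To our knowledge theirs is still the strongest bound for large cliques, with an exponent of the form $2-O(r^{-1/2})$. Even the order of the saving was therefore undetermined. We find both its order and its leading constant.

\subsection{Main results: the exponent of clique detection and an interpolation formula for quantum states}\label{sect:main}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $r_0$ such that for every fixed $r\ge r_0$,
\[
Q_{K_r}(n)=\Omega\big(n^{2-(2+\eps)/r}\big).
\]
The bound holds even for $r$-partite graphs with a known partition.
\end{theorem}

Together with \eqref{eq:upper}, this shows that the quantum query exponent of $K_r$ is
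\[
2-\frac{2+o(1)}{r}\qquad\text{as }r\to\infty .
\]
We deduce Theorem~\ref{thm:main} from a statement about every algorithm that makes few queries, whatever it computes. Let $\phi(G)$ be the unit vector held by the algorithm on input $G$ just before its final measurement.

\begin{theorem}\label{thm:interp}
For every $\eps>0$ and every $r\ge r_0(\eps)$ there are real numbers $a_S$, indexed by a finite set $\cS$ and independent of $n$, with the following property. For every $n$ there are jointly distributed random $r$-partite graphs $G_*$ and $G_S$, $S\in\cS$, on fixed parts of size $n$, such that $G_*$ always contains $K_r$, each $G_S$ is $K_r$-free with probability $1-o(1)$, and
\begin{equation}\label{eq:interp}
\E\Big\|\phi(G_*)-\sum_{S\in\cS}a_S\,\phi(G_S)\Big\|^2=o(1)\qquad(n\to\infty),
\end{equation}
uniformly over all algorithms making at most $n^{2-(2+\eps)/r}$ queries.
\end{theorem}

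\subsection{Theorems \ref{thm:main} and \ref{thm:interp} in the context of earlier work}

Theorem~\ref{thm:interp} has an analogue in approximation theory. Becker, Klein, Slote, Volberg and Zhang \cite{BKSVZ} bound a low-degree polynomial on the polydisc by its maximum on a small product set. They average the polynomial over a family of random sampling rules, note that the averages depend polynomially on a parameter of the rule, and remove the unwanted terms by an affine combination whose absolute sum does not depend on the dimension. Our formula has a similar shape, with partial plantings of a clique as the sampling rules and the $K_r$-free graphs as the sampling set. Their formula is exact, and its constant is exponential in the degree. Our $\phi$ has degree almost $n^2$, so their theorem cannot be applied directly. Our formula has a remainder, which we control using the unitarity of the algorithm.

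For small patterns there has been rapid progress since \cite{GZ}. Cornelissen, Gilani and Zhou \cite{CGZ} proved $Q_{K_3}(n)=\Omega(n^{13/12})$ using a framework of Belovs \cite{Bel26}; this is to be compared with the upper bound $O(n^{5/4})$ of \cite{LG,CLM}. Superlinear bounds have also been reported for all $2$-connected patterns \cite{Senge} and for the four-cycle \cite{C4}. The exponents of these lower bounds are close to $1$.

Our estimate of the remainder uses several known ideas. Reading the Fourier support of the state as a record of what the algorithm knows is due to Zhandry \cite{Zha}, and to Hamoudi and Magniez \cite{HM} for biased inputs. Following that record relative to a planted certificate is in the spirit of \cite{Bel26,CGZ}. Slowly varying Fourier multipliers attached to certificates are the basis of the large-alphabet lower bounds of Belovs and \v Spalek \cite{BS} and Belovs and Rosmanis \cite{BR}. Our tail bound is the disjoint-copies argument of \cite{Spe,JR}. The two ingredients that we add to reach the constant $2$ are an input with two edge densities and a multiplier built from common neighborhoods.

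\section{Discussion: optimality and consequences}

\subsection*{Sharp dependence on the size of the clique}
By \eqref{eq:upper}, the constant $2$ in Theorem~\ref{thm:main} cannot be lowered. The theorem is asymptotic in $r$. It does not give the exact exponent of any single clique, and our $r_0$ is far too large for it to bear on triangles.

\begin{question}
Is the quantum query exponent of $K_r$ equal to $2-2/r-O(r^{-2})$?
\end{question}

\subsection*{Patterns without large cliques}
If one gives up the sharp constant, density alone is enough. The following is proved in Section~\ref{sect:dense}.

\begin{theorem}\label{thm:dense}
Let $m\ge12$ be an integer, and suppose that $H$ has a subgraph $H'$ with $e(H')>(4m+1)\,v(H')$. Then $Q_H(n)=\Omega(n^{2-6/m})$.
\end{theorem}

\subsection*{Proof ideas}
Suppose that $h$ edges must be added to a random graph to complete a clique. Let $F(i)$ be the average of $\phi$ when a random set of $i$ of these edges is added. We want $F(h)$, but only the values with $i<h$ come from clique-free graphs. Any $d$ given edges are all added with probability $\binom id/\binom hd$, a polynomial of degree $d$ in $i$. Fix $j<h$ and solve the Vandermonde system $\sum_{i=0}^j b_i\,i^d=h^d$, $0\le d\le j$. Then
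\begin{equation}\label{eq:idea}
\sum_{i=0}^j b_i\,\frac{\binom id}{\binom hd}=\begin{cases}1,&d\le j,\\0,&j<d\le h.\end{cases}
\end{equation}
Thus $\sum_i b_iF(i)$ reproduces every Fourier term of $F(h)$ that involves at most $j$ edges of the clique. A query can increase the error only by carrying a term from level $j$ to level $j+1$.

This observation leads to a saving of order $1/r$, but with the wrong constant, for two reasons. First, a $K_r$-free binomial random graph has density at most about $n^{-2/r}$, and an algorithm can exploit the sparsity. We therefore make a small fraction of the edge classes much sparser and reveal them for free. The remaining classes can then have density $n^{-O(1/r^2)}$.

Second, an algorithm that has stored $\delta n$ vertices can keep querying among them, and a query-by-query estimate counts this as progress each time. To avoid that, we damp a term gradually as the planted clique becomes confined to a small set of vertices described by the recorded edges. One query changes the damping by about $1/n$, and only for about an $n^{-1}\delta^r$ fraction of the cliques. The resulting error $n^{-3/2}\delta^{r/2}$ per query matches the second term of \eqref{eq:walk}.

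\subsection*{Consequences}

\begin{corollary}
The quantum query exponent of $K_{r,r}$ is $2-\Theta(1/r)$. Every graph $H$ of large chromatic number $\chi$ has $Q_H(n)=\Omega(n^{2-O(1/\chi)})$.
\end{corollary}
\begin{proof}
The biclique has $r/2$ edges per vertex, and a graph of chromatic number $\chi$ has a subgraph of minimum degree at least $\chi-1$. Apply Theorem~\ref{thm:dense} and \eqref{eq:upper}.
\end{proof}

\begin{corollary}
The bound of Theorem~\ref{thm:main} holds for every fixed graph $H$ containing $K_r$.
\end{corollary}
\begin{proof}
We use the standard reduction through the core $H^*$ of $H$. The core is homomorphically equivalent to $H$, so it contains $K_r$, and all its endomorphisms are automorphisms. Given an $r$-partite $G$, form $G'$ from $H^*$ by replacing the vertices of an $r$-clique with the parts of $G$. Use the edges of $G$ between these parts, and join everything else as in $H^*$. A clique $K_r$ in $G$ gives a copy of $H^*$ in $G'$. Conversely, a homomorphism $H^*\to G'$ followed by the projection $G'\to H^*$ is an automorphism, so its image includes a $K_r$ of $G$. Finally, $H^*\to G'$ exists exactly when the $v(H)$-fold blow-up of $G'$ contains $H$.
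\end{proof}

\section{Interpolation from partial plantings}\label{sect:interp}

This section reduces \eqref{eq:interp} to three counting estimates. From now on $n\to\infty$ with all other parameters fixed, and $A\lesssim B$ means $A\le CB$ with $C$ independent of $n$ and of the algorithm.

\subsection{Some preparations}
Let $V_1,\dots,V_r$ be disjoint sets of $n$ vertices, and let $E_0,E_1$ be disjoint sets of pairs from $[r]$. A possible edge between $V_i$ and $V_{i'}$ has \emph{type} $ii'$. It is \emph{public} if its type is in $E_0$ and \emph{hidden} if its type is in $E_1$. Let $q$ and $p$ be fixed negative powers of $n$. Put $p_e=q$ for public edges and $p_e=p$ for hidden ones.

A \emph{transversal} $M$ is a set consisting of one vertex $M_i$ from each $V_i$. We write $M_f$ for its edge of type $f$, and $M_S=\{M_f:f\in S\}$. The symbol $\E_M$ denotes the uniform average over transversals.

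Choose $M$ uniformly. Let $B$ contain $M_{E_0}$, and every other public edge independently with probability $q$. Let $x$ contain every hidden edge independently with probability $p$. Our random graphs are
\[
G_S=B\cup x\cup M_S\quad(S\subset E_1),\qquad G_*=G_{E_1}.
\]
Fix a nonempty family $\cS$ of subsets of $E_1$ that is closed under taking subsets, and put
\[
a_S=\sum_{S'\in\cS,\ S'\supset S}(-1)^{|S'\setminus S|}.
\]
By M\"obius inversion these are the unique numbers with
\begin{equation}\label{eq:mobius}
\sum_{S\in\cS,\ S\supset S_0}a_S=\one\{S_0\in\cS\}\qquad\text{for all }S_0\subset E_1.
\end{equation}
For $\cS=\{S:|S|\le j\}$ and $h=|E_1|$ this is \eqref{eq:idea}, with $a_S=b_{|S|}/\binom h{|S|}$. We call $S\in\cS$ \emph{$f$-critical} if $S\cup\{f\}\notin\cS$.

Consider an algorithm with $T$ queries, in the usual phase-oracle form. Once $B$ is fixed, its states are functions of $x$ with values in the unit sphere of a Hilbert space. The state $\phi_0$ is constant, and
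\[
\phi_{\tau+1}(x)=U_{\tau+1}\Big(I-2\sum_{e\text{ hidden}}x_e\Pi_e\Big)\phi_\tau(x).
\]
Here $x_e\in\{0,1\}$ indicates $e\in x$, the $\Pi_e$ are mutually orthogonal projections, and the unitaries $U_\tau$ may depend on $B$.

Put $\sigma=\sqrt{p(1-p)}$. The products $\chi_D=\prod_{e\in D}(x_e-p)/\sigma$, over sets $D$ of hidden edges, form an orthonormal basis for the law of $x$. We write $g=\sum_D\widehat g(D)\chi_D$ for a vector-valued function $g$, and $\|g\|_2$ for its $L^2$ norm. For $e\notin D$,
\begin{equation}\label{eq:mult}
x_e\chi_D=p\chi_D+\sigma\chi_{D\cup e},\qquad x_e\chi_{D\cup e}=\sigma\chi_D+(1-p)\chi_{D\cup e}.
\end{equation}

Call a random pair $(B,D)$, consisting of a set of public edges and a set of hidden edges, \emph{spread} if
\[
\Pr[F\subset B\cup D]\le\prod_{e\in F}4p_e\qquad\text{for every set $F$ of public or hidden edges.}
\]
A property of $(B,D)$ holds \emph{typically} if it fails with probability $n^{-\omega(1)}$, uniformly over spread pairs.

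\begin{lemma}\label{lem:spread}
Let $B$ contain each public edge independently with probability $q$. Given $B$, choose $D$ with probability $\|\widehat{\phi_\tau}(D)\|^2$. Then $|D|\le\tau$ and $(B,D)$ is spread.
\end{lemma}
\begin{proof}
The function $\phi_\tau$ has degree at most $\tau$. Let $\partial_eg=g|_{x_e=1}-g|_{x_e=0}$. For a set $F$ of hidden edges, $\prod_{e\in F}\partial_e\,\phi_\tau$ is a signed sum of $2^{|F|}$ unit vectors. Hence, for every $B$,
\[
\sum_{D\supset F}\|\widehat{\phi_\tau}(D)\|^2=\sigma^{2|F|}\Big\|\prod_{e\in F}\partial_e\,\phi_\tau\Big\|_2^2\le(4p)^{|F|}.\qedhere
\]
\end{proof}

\begin{lemma}[cf.\ \cite{Spe,JR}]\label{lem:deletion}
Let $(B,D)$ be spread, and let $\mathcal F$ be a list of nonempty sets of at most $r^2$ edges each. Put $\mu=\sum_{F\in\mathcal F}\prod_{e\in F}4p_e$. Let $X$ count the members of $\mathcal F$ contained in $B\cup D$, and let $X^*$ be the largest number of these that share an edge. For every integer $\Lambda\ge1$, with probability at least $1-2^{-\Lambda}$,
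\[
X\le2\mu+r^2\Lambda X^*.
\]
\end{lemma}
\begin{proof}
Count ordered $\Lambda$-tuples of pairwise disjoint members contained in $B\cup D$. The expected count is at most $\mu^\Lambda$, and choosing members one at a time gives at least $(X-r^2\Lambda X^*)_+^\Lambda$ tuples. Apply Markov's inequality.
\end{proof}

In particular, take $\Lambda=\lceil\log^2n\rceil$ and let $\mathcal F$ consist of the stars with a given set of leaves and center in $V_i$. Then $X^*\le1$. Let $\pi$ be the product of the $p_e$ over one such star. A union bound shows that typically, for all sets of at most $r$ leaves and all $i$,
\begin{equation}\label{eq:codegree}
\#\{\text{common neighbors of the leaves in }V_i\}\lesssim n\pi+\log^2n .
\end{equation}

\subsection{The remainder in the interpolation formula}
For a pair $(B,D)$ define the weights
\[
w_S(M)=q^{-|E_0|}p^{-|S|}\,\one\{M_{E_0}\subset B,\ M_S\subset D\},\qquad
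W=\sum_{S\in\cS}w_S,\qquad W_f=\sum_{S\ f\text{-critical}}w_S .
\]

\begin{prop}\label{prop:main}
Let $T=o(n^2)$, and let $\theta_M(D)\in[0,1]$ be numbers with $\theta_M(\emptyset)=1$. Suppose that typically, if $|D|\le T$, then the following hold uniformly for all hidden edges $e$, where $f$ is the type of $e$:
\begin{align}
\E_M\big[W(M)\,|\theta_M(D\triangle e)-\theta_M(D)|^2\big]&\lesssim n^{-4},\label{eq:H1}\\
\E_M\big[W_f(M)\,\one\{M_f=e\}\,\theta_M(D)\big]&\lesssim n^{-4},\label{eq:H2}\\
\E_M\big[W(M)\,(1-\theta_M(D))\big]&=o(1).\label{eq:H3}
\end{align}
Then \eqref{eq:interp} holds uniformly over algorithms with at most $T$ queries.
\end{prop}

\begin{proof}
Let $P_{M,S}$ be the operator that sets $x_e=1$ for $e\in M_S$ and averages over the other coordinates in $M_{E_1}$. Put
\[
P_M=P_{M,E_1},\qquad L_M=\sum_{S\in\cS}a_SP_{M,S},\qquad \Theta_M\chi_D=\theta_M(D)\chi_D .
\]
For functions $g_{B,M}$ of $x$, set $\|g\|_*^2=\E_B\E_M\,w_\emptyset(M)\|g_{B,M}\|_2^2$, with $B$ distributed as in Lemma~\ref{lem:spread}. The factor $w_\emptyset$ is the density that plants $M_{E_0}$ in $B$, so $\|\cdot\|_*$ is the $L^2$ norm appearing in \eqref{eq:interp}.

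Let $\lambda=\sqrt{(1-p)/p}$. If $D\cap M_{E_1}=M_S$, then \eqref{eq:mobius} gives
\begin{equation}\label{eq:L}
L_M\chi_D=\one\{S\in\cS\}\,\lambda^{|S|}\chi_{D\setminus M_{E_1}}.
\end{equation}
At most $2^{|E_1|}$ sets $D$ have the same $D\setminus M_{E_1}$, and $\lambda^2\le1/p$. By Cauchy--Schwarz,
\begin{equation}\label{eq:Lnorm}
w_\emptyset(M)\,\|L_Mg\|_2^2\lesssim\sum_DW(M;D)\,\|\widehat g(D)\|^2,
\end{equation}
where we display the dependence of $W$ on $D$.

We follow the error $\mathcal E_\tau=(P_M-L_M\Theta_M)\phi_\tau$, which vanishes for $\tau=0$. Let $x^M_e=1$ for $e\in M_{E_1}$ and $x_e^M=x_e$ otherwise. Since $P_Mx_e=x_e^MP_M$,
\[
\mathcal E_{\tau+1}=U_{\tau+1}\Big(I-2\sum_ex_e^M\Pi_e\Big)\mathcal E_\tau+2U_{\tau+1}\sum_eC_{M,e}\Pi_e\phi_\tau,
\]
where
\[
C_{M,e}=L_M(\Theta_Mx_e-x_e\Theta_M)+(L_Mx_e-x_e^ML_M)\Theta_M .
\]
The operator in front of $\mathcal E_\tau$ is unitary, and the terms of the last sum lie in the orthogonal ranges of the $\Pi_e$. Thus
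\begin{equation}\label{eq:step}
\|\mathcal E_{\tau+1}\|_*\le\|\mathcal E_\tau\|_*+2\Big(\sum_e\|C_{M,e}\Pi_e\phi_\tau\|_*^2\Big)^{1/2}.
\end{equation}

We bound the two parts of $C_{M,e}$ in turn. By \eqref{eq:mult},
\[
(\Theta_Mx_e-x_e\Theta_M)\chi_D=\sigma\big(\theta_M(D\triangle e)-\theta_M(D)\big)\chi_{D\triangle e}.
\]
As $\cS$ is closed under subsets, $\sigma^2W(M;D\triangle e)\le\sigma^2(1+1/p)W(M;D)\le W(M;D)$. So \eqref{eq:Lnorm} controls the first part.

The second part vanishes unless $e=M_f$. In that case $L_Mx_e-x_e^ML_M=L_M(x_e-1)$. If $e\notin D$ and $D\cap M_{E_1}=M_S$, then \eqref{eq:mult} and \eqref{eq:L} show that this operator sends $\chi_D$ and $\chi_{D\cup e}$ to $-(1-p)$ and $\sigma$ times
\[
\big(\one\{S\in\cS\}-\one\{S\cup\{f\}\in\cS\}\big)\lambda^{|S|}\chi_{D\setminus M_{E_1}},
\]
respectively. Only $f$-critical sets $S$ contribute, so $L_M(x_e-1)$ satisfies \eqref{eq:Lnorm} with $W_f$ in place of $W$. Altogether, $w_\emptyset(M)\|C_{M,e}g\|_2^2$ is at most a constant times
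\[
\sum_D\Big(W(M;D)|\theta_M(D\triangle e)-\theta_M(D)|^2+W_f(M;D)\one\{M_f=e\}\theta_M(D)\Big)\|\widehat g(D)\|^2 .
\]

Take $g=\Pi_e\phi_\tau$, average over $B$ and $M$, and sum over $e$, using $\sum_e\|\Pi_e\widehat{\phi_\tau}(D)\|^2\le\|\widehat{\phi_\tau}(D)\|^2$. By Lemma~\ref{lem:spread}, \eqref{eq:H1} and \eqref{eq:H2}, the typical pairs contribute $O(n^{-4})$. The others contribute $n^{-\omega(1)}$, since all weights are $n^{O(1)}$. Now \eqref{eq:step} gives $\|\mathcal E_T\|_*\lesssim Tn^{-2}=o(1)$. In the same way, \eqref{eq:Lnorm} and \eqref{eq:H3} give $\|L_M(I-\Theta_M)\phi_T\|_*=o(1)$. Therefore
\[
\Big\|P_M\phi_T-\sum_{S\in\cS}a_SP_{M,S}\phi_T\Big\|_*=o(1).
\]
Finally, $P_M\phi_T=\phi(G_*)$. Also $\|P_{M,S}\phi_T-\phi(G_S)\|_*\lesssim\sqrt p=o(1)$, because $x$ meets $M_{E_1}$ with probability $O(p)$.
\end{proof}

\section{Cliques}\label{sect:cliques}

\subsection{A random graph with two densities}
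Let $\gamma\le1/20$ be the reciprocal of an integer, and set
\[
R=3\gamma^{-2},\qquad s=5R\gamma^{-2},\qquad c=4(R+8).
\]
Let $t$ be sufficiently large in terms of $\gamma$, and let $r=st$. Divide $[r]$ into $s$ \emph{blocks} of size $t$. Let $E_0$ consist of the pairs inside a block and $E_1$ of all other pairs, so that $h=|E_1|=\binom s2t^2$. Put
\[
q=n^{-\beta},\quad\beta=\frac{2(t-c)}{t(t-1)},\qquad p=n^{-\alpha},\quad\alpha=\frac{cs+1}{h},
\]
and let $\cS=\{S\subset E_1:|S|\le j\}$ with $j=h-2rt$. Note that $\alpha,\beta\le2/t$ and $\alpha r=O(1/t)$. In this section the constants in $O(1/t)$ depend only on $\gamma$.

For $S\subset E_1$ and $U\subset[r]$, let $S[U]$ be the set of pairs of $S$ inside $U$, and define
\[
\psi_S(U)=|U|-\beta\,|E_0[U]|-\alpha\,|S[U]|.
\]
Without planting, the pattern $(E_0\cup S)[U]$ has $n^{\psi_S(U)}$ copies in expectation. In particular $\psi_{E_1}([r])=-1$.

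\begin{lemma}\label{lem:exponents}
Let $S\in\cS$. Then $\psi_S(U)\ge\min\{|U|,R+8\}-c^2/t$ for all $U\subset[r]$, and $G_S$ is $K_r$-free with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Let $U$ have $u_i$ elements in block $i$, and put $u=|U|$ and $\nu=u/r$. The function $g(y)=y-\beta y(y-1)/2$ is concave, with $g(0)=0$ and $g(t)=c$. Hence
\begin{equation}\label{eq:concave}
\psi_\emptyset(U)=\sum_ig(u_i)\ge cs\nu,\qquad |E_1[U]|\le\binom s2\Big(\frac us\Big)^2=h\nu^2 .
\end{equation}

If $u\le c$, then $\psi_S(U)\ge u-\frac2t\binom u2\ge u-c^2/t$.

If $u>c$ and $\nu\le1/4$, then \eqref{eq:concave} gives $\alpha|S[U]|\le(cs+1)\nu^2\le\frac12\psi_\emptyset(U)$. For $t\ge2c$ we have $g(y)\ge y/2$ on $[0,c]$, and then $g\ge c/2$ on $[c,t]$ by concavity. So $\psi_\emptyset(U)\ge c/2$ and $\psi_S(U)\ge c/4=R+8$.

If $\nu>1/4$, we use $j\le h(1-4/s)$. It gives $|S[U]|\le h\min\{\nu^2,1-4/s\}\le h\nu(1-2/s)$, and so
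\[
\psi_S(U)\ge\nu\big(cs-(cs+1)(1-2/s)\big)\ge\nu c\ge R+8 .
\]

For the second claim, \eqref{eq:concave} gives $\psi_{E_1}(U)\ge-\nu^2$. Every $K_r$ in $G_S$ is a transversal. The expected number of them that agree with $M$ exactly on a set $U\ne[r]$ is at most $n^{-1-\psi_{E_1}(U)}\le n^{-1+\nu^2}=o(1)$. The transversal $M$ itself is a clique with probability at most $p$.
\end{proof}

\subsection{Few copies concentrate on a small set of vertices}
Suppose that a vertex set $Z_I$ is given for every set $I$ of at most $R$ vertices. We say that $M$ is \emph{$\ell$-caught} by $(Z_I)$ if $|M\cap Z_I|\ge\ell$ for some $I\subset M$ with $|I|\le R$.

\begin{lemma}\label{lem:count}
Typically the following holds for all integers $\ell\ge\gamma r$, all $\zeta\le1$, all families $(Z_I)$ with $|Z_I|\le\zeta n$, and all sets $Y_0$ of at most two vertices:
\[
\E_M\big[W(M)\,\one\{Y_0\subset M,\ M\text{ is $\ell$-caught}\}\big]\lesssim n^{\gamma-|Y_0|}\big(\zeta^{\ell-\gamma r}+n^{-3}\big).
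\]
\end{lemma}
\begin{proof}
Write $J=B\cup D$ and $\mu_S=n^rq^{|E_0|}p^{|S|}$. Let $Y$ be a partial transversal with index set $U$. For $S\in\cS$, let $X_S(Y)$ count the transversals $M\supset Y$ with $M_f\in J$ for every $f\in E_0\cup S$ not contained in $U$.

\emph{Step 1: all extensions.} For $U\ne[r]$, Lemma~\ref{lem:deletion} with $\Lambda=\lceil\log^2n\rceil$ and a union bound show that typically
\[
X_S(Y)\lesssim\mu_Sn^{-\psi_S(U)}+\log^2n\cdot\max_{Y'\supsetneq Y}X_S(Y')
\]
for all $S$ and $Y$. For $U=[r]$ we have $X_S(Y)=1=\mu_Sn^{-\psi_S(U)}$. Downward induction and Lemma~\ref{lem:exponents} give
\begin{equation}\label{eq:base}
X_S(Y)\lesssim(\log n)^{2r}\,n^{c^2/t-|Y|}\mu_S\qquad\text{whenever }|Y|\le R+8 .
\end{equation}

\emph{Step 2: extensions inside a small set.} For $S\in\cS$, $|U|\le R+6$ and arbitrary sets $A_i\subset V_i$, $i\notin U$, consider the list of edge sets
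\begin{equation}\label{eq:list}
\{M_f: f\in E_0\cup S,\ f\cap U=\emptyset\},\qquad (M_i)_{i\notin U}\in\prod_{i\notin U}A_i .
\end{equation}
There are $O(2^{rn})$ such lists. So typically all of them satisfy the conclusion of Lemma~\ref{lem:deletion} with $\Lambda=2rn$. Assume this, together with \eqref{eq:codegree} and \eqref{eq:base}. The rest of the proof is deterministic.

Fix a vertex set $Z$ with $|Z|\le\zeta n$ and a set $Q\subset[r]$ of size $\ell$. Let $X_S^Z(Y)$ count those $M$ counted by $X_S(Y)$ for which $M_i\in Z$ for all $i\in Q\setminus U$. Put
\[
m_u=\max_{S\in\cS}\ \max_{|Y|=u}\ \frac{n^uX_S^Z(Y)}{\mu_S}.
\]
Take $S\in\cS$ and $Y$ with $|Y|=u\le R+6$. Let $S'$ consist of the pairs of $S$ disjoint from $U$. Then $X_S^Z(Y)\le X_{S'}^Z(Y)$ and $\mu_{S'}\le p^{-ur}\mu_S=n^{O(1/t)}\mu_S$.

For $i\notin U$, let $A_i$ be the set of vertices of $V_i$ adjacent in $J$ to all vertices of $Y$ whose index is in the block of $i$. If $i\in Q$, intersect this set with $Z$. Then $X_{S'}^Z(Y)$ is the number of members of the list \eqref{eq:list}, formed with $S'$, that lie in $J$.

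If the block of $i$ contains $d$ indices of $U$, then $|A_i|\lesssim nq^d$ by \eqref{eq:codegree}. The blocks meeting $U$ contain at most $ut\le\gamma r$ indices. So at least $\ell-\gamma r$ indices have $d=0$ and $|A_i|\le\zeta n$. The parameter $\mu$ of the list therefore satisfies
\[
\mu\lesssim\zeta^{\ell-\gamma r}\,n^{-u}q^{-u^2}\mu_{S'},
\]
where $q^{-u^2}=n^{O(1/t)}$ accounts for the public pairs inside $U$. Every edge $e$ occurring in the list has both endpoints outside $Y$. Hence the number of members in $J$ that contain $e$ is at most $X^Z_{S'}(Y\cup e)\le n^{-u-2}m_{u+2}\,\mu_{S'}$. Since $\Lambda=2rn$, we obtain
\[
m_u\lesssim n^{O(1/t)}\big(\zeta^{\ell-\gamma r}+n^{-1}m_{u+2}\big)\qquad(u\le R+6).
\]
Apply this three times and then use \eqref{eq:base}. For large $t$ the result is
\begin{equation}\label{eq:mu}
m_u\lesssim n^\gamma\big(\zeta^{\ell-\gamma r}+n^{-3}\big)\qquad(u\le R+2).
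\end{equation}

\emph{Step 3: summation.} The expectation in the lemma is at most the sum of $X_S^{Z_I}(Y_0\cup I)/\mu_S$ over $S$, $Q$ and those $I$ for which $Y_0\cup I$ is a partial transversal. There are $O(n^{u-|Y_0|})$ sets $I$ with $|Y_0\cup I|=u$, so \eqref{eq:mu} finishes the proof.
\end{proof}

\subsection{The multiplier}
Set
\[
\Delta=n^{1-(1+10\gamma)/r},\qquad\rho=n^{-\gamma/r},\qquad k=(1-3\gamma)r,\qquad\clip(y)=\min\{1,\max\{0,y\}\}.
\]
Both $\Delta$ and $n\rho^R$ are at least $n^{1-\gamma}$. In this subsection, degrees and adjacency refer to the graph $D$. For a vertex $v$ and a vertex set $I$ define
\[
\eta(v)=\clip\Big(\frac{\deg v}{\Delta}-1\Big),\quad
N(I)=\sum_{z\text{ adjacent to all of }I}\clip\Big(3-\frac{\deg z}{\Delta}\Big),\quad
\xi(I)=\clip\Big(\frac{N(I)}{rn\rho^{|I|}}-1\Big).
\]
Thus $\eta(v)$ is a smoothed indicator that $v$ has high degree, and $\xi(I)$ is a smoothed indicator that $I$ has many common neighbors of low degree. Note that $\xi(\emptyset)=0$.

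Let $\kappa_M(D)$ be the largest of the numbers
\[
\min_{v\in K}\eta(v)\qquad\text{and}\qquad\min\Big\{1-\xi(I),\ \min_{v\in K}\xi(I\cup v)\Big\},
\]
where $K\subset M$ has $k$ elements and $I\subset M\setminus K$ has fewer than $R$ elements. Our multiplier is
\[
\theta_M(D)=\clip\big(1-2\kappa_M(D)\big).
\]
When $D=\emptyset$, both $\eta$ and $\xi$ vanish, so $\theta_M(\emptyset)=1$.

\begin{lemma}\label{lem:multiplier}
Let $|D|\le2\Delta^2$. There are families $(Z_I)$ and $(Z_I')$, depending only on $D$, with $|Z_I|\le10\Delta/\rho$ and $|Z_I'|\le2rn\rho^R$, such that the following hold for every $M$.
\begin{enumerate}
\item[(a)] For each hidden edge $e$,
$|\theta_M(D\triangle e)-\theta_M(D)|\lesssim n^{-1+\gamma}\one\{e\cap M\ne\emptyset\}+n^{-2+2\gamma}$.
\item[(b)] If $\theta_M(D)<1$, then $M$ is $k$-caught by $(Z_I)$.
\item[(c)] If $\theta_M(D)>0$ and $M_S\subset D$ for some $S\subset E_1$ with $|S|=j$, then $M$ is $2\gamma r$-caught by $(Z_I')$.
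\end{enumerate}
\end{lemma}
\begin{proof}
(a) Toggling $e$ changes $\eta(v)$ only for $v\in e$, and then by at most $1/\Delta$. In $N(I)$ only the two terms with $z\in e$ can change. Their weights move by at most $1/\Delta$, and their adjacency to $I$ is unaffected unless $e$ meets $I$. So for $I\subset M$ with $|I|\le R$, the value $\xi(I)$ changes by at most $2(\one\{e\cap M\neq\emptyset\}+1/\Delta)/(n\rho^R)$. Maxima, minima and $\clip$ preserve such bounds.

(b) Let $Z_I$ consist of the vertices of degree greater than $\Delta$ and, if $\xi(I)<1$, also of the vertices $v\notin I$ with $\xi(I\cup v)>0$. If $\kappa_M(D)>0$, then $M$ is $k$-caught by this family. There are at most $2|D|/\Delta\le4\Delta$ vertices of the first kind. Every $z$ contributing to $N(I)$ has degree at most $3\Delta$, so $\xi(I)<1$ implies
\[
\sum_{v\notin I}N(I\cup v)\le3\Delta N(I)\le6\Delta\,rn\rho^{|I|}.
\]
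A vertex of the second kind has $N(I\cup v)>rn\rho^{|I|+1}$, so there are at most $6\Delta/\rho$ of them.

(c) If $|I|=R$ and $\xi(I)<1$, let $Z_I'$ be the set of common neighbors of $I$ of degree at most $2\Delta$. Then $|Z'_I|\le N(I)\le2rn\rho^R$. For all other $I$ let $Z_I'=\emptyset$.

Call a vertex of $M$ \emph{deficient} if its index lies in more than $4t/\gamma$ pairs of $E_1\setminus S$. Since $|E_1\setminus S|=2rt$, fewer than $\gamma r$ vertices are deficient. We now grow a set $I\subset M$ from $\emptyset$, keeping $\xi(I)<1/2$. By assumption $\kappa_M(D)<1/2$. So while $|I|<R$, fewer than $k$ vertices $v\in M\setminus I$ have $\xi(I\cup v)\ge1/2$. This leaves more than $3\gamma r-R\ge\gamma r$ candidates, and we add one that is not deficient. We end with a set $I$ of $R$ non-deficient vertices and $\xi(I)<1/2$.

Each vertex of $I$ is adjacent to all but at most $t+4t/\gamma\le5t/\gamma$ vertices of $M$. Hence all but at most $5Rt/\gamma=\gamma r$ vertices of $M$ are common neighbors of $I$. Again because $\kappa_M(D)<1/2$, more than $3\gamma r$ vertices of $M$ have $\eta<1/2$, and so have degree at most $2\Delta$. Thus $|M\cap Z_I'|\ge2\gamma r$.
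\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:interp}}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
First let $r=st$ as above. We verify the hypotheses of Proposition~\ref{prop:main} for
\[
T=\Delta^2=n^{2-(2+20\gamma)/r}.
\]
For the family $(Z_I)$ we use Lemma~\ref{lem:count} with $\ell=k$ and $\zeta=10\,n^{-(1+9\gamma)/r}$. Since $\gamma\le1/20$,
\[
\zeta^{k-\gamma r}\lesssim n^{-(1+9\gamma)(1-4\gamma)}\le n^{-1-3\gamma}.
\]
Lemma~\ref{lem:count} holds for all families at once, so we may use the family attached to either $D'=D$ or $D'=D\triangle e$. By Lemma~\ref{lem:multiplier}(b),
\begin{equation}\label{eq:damped}
\E_M\big[W(M)\,\one\{Y_0\subset M,\ \theta_M(D')<1\}\big]\lesssim n^{-|Y_0|-1-2\gamma}.
\end{equation}
The case $Y_0=\emptyset$ gives \eqref{eq:H3}. The difference in \eqref{eq:H1} vanishes unless $\theta_M(D')<1$ for one of the two choices of $D'$. Combining Lemma~\ref{lem:multiplier}(a) with \eqref{eq:damped}, where $Y_0$ is an endpoint of $e$ or is empty, we bound the left side of \eqref{eq:H1} by a constant times
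\[
n^{-2+2\gamma}\cdot n^{-2-2\gamma}+n^{-4+4\gamma}\cdot n^{-1-2\gamma}\lesssim n^{-4}.
\]

Every $f$-critical set has exactly $j$ elements. By Lemma~\ref{lem:multiplier}(c), each $M$ contributing to \eqref{eq:H2} is therefore $2\gamma r$-caught by $(Z_I')$. Use Lemma~\ref{lem:count} with $Y_0=e$, $\ell=2\gamma r$ and $\zeta=2r\rho^R$. As $\zeta^{\gamma r}\lesssim n^{-\gamma^2R}=n^{-3}$, the left side of \eqref{eq:H2} is $O(n^{\gamma-5})$.

So \eqref{eq:interp} holds for algorithms with at most $T$ queries. The graph $G_*$ contains the clique $M$, and Lemma~\ref{lem:exponents} shows that each $G_S$, $S\in\cS$, is $K_r$-free with probability $1-o(1)$.

For general $r$, choose $\gamma\le\eps/21$ and put $r'=s\lfloor r/s\rfloor$. If $r$ is large, then $(2+20\gamma)/r'\le(2+\eps)/r$. Take the construction for $r'$ and add $r-r'$ parts, each completely joined to all other parts.
\end{proof}

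\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat graphs with $r$ parts of size $n$. Let $A=\sum_S|a_S|$. Then $A\ge1$ by \eqref{eq:mobius}, and $A$ does not depend on $n$. A constant number of repetitions reduces the error of a clique detection algorithm to $(4A)^{-2}$. Let $\Pi$ be the accepting projection of the repeated algorithm. If that algorithm made at most $n^{2-(2+\eps)/r}$ queries, Theorem~\ref{thm:interp} would give
\[
\sqrt{15/16}\le\big(\E\|\Pi\phi(G_*)\|^2\big)^{1/2}\le\sum_{S\in\cS}|a_S|\big(\E\|\Pi\phi(G_S)\|^2\big)^{1/2}+o(1)\le\tfrac14+o(1),
\]
which is false for large $n$.
\end{proof}

\section{Dense patterns}\label{sect:dense}

For Theorem~\ref{thm:dense} we need neither public edges nor a multiplier.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Identify $V(H)$ with $[r]$. In the setting of Section~\ref{sect:interp}, take
\[
E_0=\emptyset,\qquad E_1=E(H),\qquad p=n^{-1/(4m+1)},\qquad\theta_M\equiv1,\qquad T=n^{2-6/m}\ge n^{3/2}.
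\]
Let $\cS$ consist of the subsets of $E(H)$ with no matching of size $m+1$.

Each $S\in\cS$ has a vertex cover of size at most $2m$, so any $u$ vertices of $M$ span at most $2mu$ edges of $M_S$. The expected number of copies of $H'$ in $G_S$ that use exactly $u$ vertices of $M$ is therefore at most a constant times
\[
n^{v(H')-u}p^{e(H')-2mu}\le n^{v(H')}p^{e(H')}=o(1).
\]
So $G_S$ is $H$-free with probability $1-o(1)$, while $G_*$ contains $H$. As in the proof of Theorem~\ref{thm:main}, it remains to establish \eqref{eq:interp}. Conditions \eqref{eq:H1} and \eqref{eq:H3} are trivial, and we check \eqref{eq:H2}.

Let $|D|\le T$. By \eqref{eq:codegree} we may assume that any $d\le4m$ distinct vertices have $O(np^d)$ common neighbors in $D$. Give each edge of $D$ weight $1/p$, and all other pairs weight $0$. Let $S$ be $f$-critical. Then $S$ has a maximum matching $f_1,\dots,f_m$ disjoint from $f$. Fix $M_f=e$, and let $\Phi_i$ be the average over $M$ of the product of the weights of the edges with types in $S[f\cup f_1\cup\dots\cup f_i]$. Thus $\Phi_0=1$.

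An unmatched index has all its $S$-neighbors among the $2m$ matched ones, so averaging over its vertex costs a constant factor. Hence $S$ contributes $O(n^{-2}\Phi_m)$ to \eqref{eq:H2}, and we must show that $\Phi_m\lesssim n^{-2}$.

Fix $i$. Let $w$ be the product of weights whose average is $\Phi_{i-1}$. Let $X$ be the average, over the two endpoints of $M_{f_i}$, of the weight of $M_{f_i}$ times the weights of the edges of $M_S$ joining it to $M_{f_1},\dots,M_{f_{i-1}}$. At most four pairs of $S$ join $f_i$ to $f$, so H\"older's inequality gives
\begin{equation}\label{eq:holder}
\Phi_i\le p^{-4}\,\E[wX]\le p^{-4}\,\Phi_{i-1}^{1-1/m}\big(\E[wX^m]\big)^{1/m}.
\end{equation}
Expand $X^m$ as a sum over $m$-tuples of edges of $D$ of type $f_i$, each tuple carrying the factor $(pn^2)^{-m}$. Suppose that $d$ of the $2m$ endpoints of a tuple repeat earlier ones. Choose the vertices of $M_{f_1},\dots,M_{f_{i-1}}$ one at a time. Each must be adjacent to a list of fewer than $4m$ vertices already fixed, and this list has at most $d$ repetitions. So each contributes a factor $O(p^{-d})$ to the average, and together they contribute $O(p^{-2md})$.

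When the edges of the tuple are chosen in order, there are at most $T$ choices with no repeated endpoint, $O(np)$ choices with one, and $O(1)$ choices with two. Since $p^{-4m}\le n$ and $T\ge n^{3/2}$,
\[
\big(\E[wX^m]\big)^{1/m}\lesssim\frac{T+np^{1-2m}+p^{-4m}}{pn^2}\lesssim\frac{T}{pn^2}.
\]
We have $Tp^{-5}n^{-2}\le n^{-4/m}$, so \eqref{eq:holder} becomes $\Phi_i\lesssim n^{-4/m}\,\Phi_{i-1}^{1-1/m}$. Iterating,
\[
\Phi_m\lesssim n^{-4(1-(1-1/m)^m)}\le n^{-2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{BKSVZ23}

\bibitem[Amb07]{Amb} A. Ambainis, \emph{Quantum walk algorithm for element distinctness}, SIAM J. Comput. 37 (2007).

\bibitem[BKSVZ23]{BKSVZ} L. Becker, O. Klein, J. Slote, A. Volberg and H. Zhang, \emph{Dimension-free discretizations of the uniform norm by small product sets}, arXiv preprint, October 2023.

\bibitem[Bel12]{Bel12} A. Belovs, \emph{Learning-graph-based quantum algorithm for $k$-distinctness}, FOCS 2012.

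\bibitem[Bel26]{Bel26} A. Belovs, \emph{Tight quantum lower bound for $k$-distinctness}, preprint, 2026.

\bibitem[BR14]{BR} A. Belovs and A. Rosmanis, \emph{On the power of non-adaptive learning graphs}, Comput. Complexity 23 (2014).

\bibitem[B\v S13]{BS} A. Belovs and R. \v Spalek, \emph{Adversary lower bound for the $k$-sum problem}, ITCS 2013.

\bibitem[CLM16]{CLM} T. Carette, M. Lauri\`ere and F. Magniez, \emph{Extended learning graphs for triangle finding}, arXiv:1609.07786.

\bibitem[CE05]{CE} A. M. Childs and J. M. Eisenberg, \emph{Quantum algorithms for subset finding}, Quantum Inf. Comput. 5 (2005).

\b\allowbreak{}
\bibitem[CGZ26]{CGZ} A. Cornelissen, A. S. Gilani and X. Zhou, \emph{A quantum lower bound for triangle finding}, arXiv:2611.06751.

\bibitem[FC26]{C4} \emph{A superlinear quantum query lower bound for four-cycle detection}, arXiv:2612.16258.

\bibitem[GZ26]{GZ} A. S. Gilani and X. Zhou, \emph{Superlinear quantum query lower bounds for subgraph detection}, arXiv:2609.40263.

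\bibitem[HM23]{HM} Y. Hamoudi and F. Magniez, \emph{Quantum time--space tradeoff for finding multiple collision pairs}, ACM Trans. Comput. Theory 15 (2023).

\bibitem[JR04]{JR} S. Janson and A. Ruci\'nski, \emph{The deletion method for upper tail estimates}, Combinatorica 24 (2004).

\bibitem[LG14]{LG} F. Le Gall, \emph{Improved quantum algorithm for triangle finding via combinatorial arguments}, FOCS 2014.

\bibitem[LMS12]{LMS} T. Lee, F. Magniez and M. Santha, \emph{A learning graph based quantum query algorithm for finding constant-size subgraphs}, Chicago J. Theoret. Comput. Sci. (2012).

\bibitem[MSS07]{MSS} F. Magniez, M. Santha and M. Szegedy, \emph{Quantum algorithms for the triangle problem}, SIAM J. Comput. 37 (2007).

\bibitem[Sen26]{Senge} S. Senge, \emph{LAIF: Autoresearch for the rest of us}, arXiv:2612.01141, Section 10.33.14.

\bibitem[\v SS06]{SS} R. \v Spalek and M. Szegedy, \emph{All quantum adversary methods are equivalent}, Theory Comput. 2 (2006).

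\bibitem[Spe90]{Spe} J. Spencer, \emph{Counting extensions}, J. Combin. Theory Ser. A 55 (1990).

\bibitem[Zha19]{Zha} M. Zhandry, \emph{How to record quantum queries, and applications to quantum indifferentiability}, CRYPTO 2019.

\bibitem[Zhu12]{Zhu} Y. Zhu, \emph{Quantum query complexity of constant-sized subgraph containment}, Int. J. Quantum Inf. 10 (2012), 1250019.

\end{thebibliography}

\end{document}
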